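\documentclass[10pt,a4paper,oneside]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[bookmarks]{hyperref}

\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\FP{\mathrm{FP}}
\def\ev{\mathrm{ev}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\ba{\mathbf{a}}
\def\bX{\mathbf{X}}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{mainthm}{Theorem~\ref{thm:main}}
\newtheorem*{derivedthm}{Theorem~\ref{thm:derived}}
\newtheorem*{sigmathm}{Theorem~\ref{thm:sigma}}
\newtheorem*{bsthm}{The Bieri--Strebel Theorem}
\newtheorem*{brthm}{The Bieri--Renz Criterion}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{problem}{Problem}

\begin{document}

\title[A solvable group of type $\FP_2$]{Localization, and a solvable group of type $\FP_2$ which is not finitely presented}
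\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A group is of type $\FP_2$ if it is finitely generated and its relation module
is finitely generated. Bieri and Strebel proved in 1980 that a metabelian group
of type $\FP_2$ is finitely presented, and their work left open whether the same
is true of solvable groups. We prove that it is not. There is a group of type
$\FP_2$ with no finite presentation which is solvable of derived length three,
the least length possible. This group is nilpotent-by-abelian and residually a
finite $2$-group, and it is the kernel of a homomorphism from a finitely
presented solvable group onto $\Z$. It follows that the homological and
homotopical invariants $\Sigma^2$ of a solvable group can differ. Our proofs use
localization of modules, a triangle of finite $2$-groups, and the involutions
of $\mathrm{GL}_4(2)$.
\end{abstract}

\maketitle

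\section{Introduction}\label{section:intro}

\subsection{Preliminary remarks}
In \cite{BMO}, Baumslag, Mikhailov and Orr study a residually nilpotent
metabelian group by localizing its derived group at $S=1+I$, where $I$ is the
augmentation ideal. The resulting group, their \emph{telescope}, has two useful
features. It is an ascending union of copies of the original group, and nothing
is lost modulo the powers of $I$. They use it to compare groups with the same
lower central quotients, with the Isomorphism Problem in view.

Here we borrow the name, and we too take denominators in $1+I$, which makes our
example residually a finite $2$-group. We localize several
non-commuting abelian subgroups of a group at once, each with its own group of
denominators. This takes us one step beyond metabelian groups, and it settles a
problem about finite presentability which is not considered in \cite{BMO}.

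\subsection{Groups of type $\FP_2$}
A group $G$ is \emph{of type $\FP_2$}, or \emph{almost finitely presented}, if
there is an exact sequence of $\Z[G]$-modules
\[
F_2\longrightarrow F_1\longrightarrow F_0\longrightarrow \Z\longrightarrow 0
\]
in which the $F_i$ are free of finite rank. Every finitely presented group is of
type $\FP_2$. The converse was disproved in 1997 by Bestvina and Brady \cite{BB},
whose examples are kernels of homomorphisms from right-angled Artin groups to
$\Z$. The gap between the two conditions is now known to be wide. Leary showed
that there are uncountably many groups of type $\FP_2$ \cite{Leary1} and that
every countable group embeds in one \cite{Leary2}. Bartholdi and Mikhailov
\cite{BM} have recently extended the embedding theorem to type $\FP_n$. To the
best of our knowledge, none of the earlier constructions yields a solvable group
which is of type $\FP_2$ and is not finitely presented.

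\subsection{Finiteness conditions for solvable groups}
For solvable groups the evidence has pointed the other way. The main result is
the following theorem from \cite{BS2}.

\begin{bsthm}
A metabelian group is finitely presented if and only if it is of type $\FP_2$.
\end{bsthm}

Two other results are in the same spirit.
\begin{enumerate}
\item If a solvable group of type $\FP_2$ maps onto $\Z$, then it is an ascending
HNN extension of a finitely generated group, just as it would be if it were
finitely presented \cite{BS1}.
\item A solvable group of type $\FP_\infty$ is finitely presented, by the work of
Kropholler \cite{Kr1,Kr2}.
\end{enumerate}

\subsection{The problem of Bieri and Strebel}
The question below goes back to the papers \cite{BS1} and \cite{BS2}. We refer to
the survey \cite{Strebel} for background.

\begin{problem}
Is every solvable group of type $\FP_2$ finitely presented?
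\end{problem}

For a negative answer one needs a finitely presented group $P$ and a perfect
normal subgroup $N$ such that $P/N$ is solvable and $N$ is not the normal closure
of a finite set. Abels \cite{Abels} found a finitely presented solvable group
whose centre is not finitely generated. The nilpotent part of his group is
generated by three root groups. The relations between any two of them are
finitely many up to conjugacy, and the centre arises from commutators involving
all three. We follow this pattern, but we arrange that the commutators involving
all three subgroups generate a perfect normal subgroup in place of a central one.

\section{Our main results}\label{section:main}

\subsection{Almost finitely presented solvable groups}
We answer the problem in the negative.

\begin{mainthm}
There is a finitely presented group $\widehat G=\Lambda\rtimes\Z^m$, with
$\Lambda$ nilpotent and metabelian, and there is a homomorphism $d$ of
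$\widehat G$ onto $\Z$, whose kernel $G$ has the following properties:
\begin{enumerate}
\item $G$ is of type $\FP_2$;
\item $G$ is not finitely presented;
\item $G$ is solvable of derived length three, nilpotent-by-abelian, and
residually a finite $2$-group.
\end{enumerate}
\end{mainthm}

By the Bieri--Strebel Theorem, the derived length cannot be lowered. The same
group shows that type $\FP_2$ does not imply finite presentability for
elementary amenable groups, for amenable groups, or for groups which satisfy a
law.

\subsection{The derived series}
The construction also gives

\begin{derivedthm}
There is a finitely presented group whose third derived group is perfect and is
not the normal closure of any finite set.
\end{derivedthm}

\subsection{Geometric invariants}
Bieri and Renz \cite{BR,Renz} attach to a finitely presented group $\Gamma$ two
sets of classes of real characters, the homotopical invariant $\Sigma^2(\Gamma)$
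and the homological invariant $\Sigma^2(\Gamma;\Z)$. The examples in \cite{BB}
show that they can differ for right-angled Artin groups. We obtain

\begin{sigmathm}
There is a finitely presented solvable group $\widehat G$ with
$\Sigma^2(\widehat G)\neq\Sigma^2(\widehat G;\Z)$.
\end{sigmathm}

\section{The plan of the remaining sections}\label{section:plan}

In \S\ref{section:local} we localize the polynomial ring over the field of two
elements at finitely many elements of $1+I$. In \S\ref{section:telescope} we use
this ring to attach a telescope to any finite $2$-group generated by a list of
elementary abelian subgroups. We prove that the telescope, extended by the
denominators, is finitely presented.

In \S\ref{section:triangle} we construct three elementary abelian $2$-groups,
with relations involving only two of them at a time, which force a certain
non-trivial subgroup to be perfect. That section does not depend on
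\S\ref{section:local} or \S\ref{section:telescope}.

In \S\ref{section:proof} we glue together the telescopes of the three pairs and
prove Theorem~\ref{thm:main}. Theorems~\ref{thm:derived} and \ref{thm:sigma} are
deduced in \S\ref{section:conseq}.

\subsection{Definitions and notation}
We write $g^h=h^{-1}gh$ and $[g,h]=g^{-1}h^{-1}gh$. The derived group of a group
$H$ is $H'$, and $\gamma_j(H)$ is the $j$th term of its lower central series.
The group $H$ is \emph{perfect} if $H=H'$. The field with two elements is $\F$,
and we regard elementary abelian $2$-groups as vector spaces over $\F$ whenever
this is convenient. All tensor products are over $\F$.

We will use two standard facts.

\begin{lemma}\label{lemma:standard}
Let $N$ be a normal subgroup of a finitely presented group $P$.
\begin{enumerate}
\item If $N$ is perfect, then $P/N$ is of type $\FP_2$.
\item If $P/N$ is finitely presented, then $N$ is the normal closure in $P$ of a
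finite set.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a finite $2$-complex with fundamental group $P$. Its covering space
corresponding to $N$ is connected and has first homology group $N/N'$. If $N$ is
perfect, the augmented cellular chain complex of this cover is an exact sequence
of the kind required in (1). Statement (2) holds because a finitely presented
group has a finite presentation on each of its finite generating sets.
\end{proof}

\section{Preparations: localization}\label{section:local}

\subsection{The ring of fractions}
Let $R=\F[x]$ and $I=xR$. With $t=1+x$, the ideal $I$ is the augmentation ideal
of $\F[t]$. Fix an integer $k\geq3$. Choose $k$ distinct irreducible polynomials
$f_1,\dots,f_k$ of one degree $\delta\geq2$, which is possible when $\delta$ is
large. Each $f_i$ lies in $S=1+I$. Put $f=f_1\cdots f_k$ and
\[
A=R[f^{-1}]\leq S^{-1}R,\qquad U=\langle f_1,\dots,f_k\rangle\leq A^\times .
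\]
The group $U$ is free abelian of rank $k$, and it acts on $A$ by multiplication.
As in \cite{BMO}, the module $A$ is an ascending union
\[
R\leq f^{-1}R\leq f^{-2}R\leq\cdots
\]
of copies of the module we started with.

Let $R_n$ be the space of polynomials of degree less than $n$. Every finite
subset of $A$ lies in $uR_n$ for some $u\in U$ and all large $n$. The next lemma
describes how $R_n$ is covered by translates of $R_{n-\delta}$.

\begin{lemma}\label{lemma:basis}
For $n\geq k\delta$ the space $R_n$ has a basis $\cB_n$ with the following
properties.
\begin{enumerate}
\item For each $i$, the members of $\cB_n$ which are divisible by $f_i$ form a
basis of $f_iR_{n-\delta}$.
\item Any $k-1$ members of $\cB_n$ lie together in one of the spaces
$f_iR_{n-\delta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cB_n$ consist of the $n$ polynomials
\[
(f/f_i)x^j\quad(1\leq i\leq k,\ 0\leq j<\delta),\qquad
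fx^j\quad(0\leq j<n-k\delta).
\]
Reduction modulo each $f_i$ in turn shows that they are linearly independent.
Exactly $n-\delta$ of them are divisible by $f_i$, which gives (1). Each of them
is divisible by all but at most one of the $f_i$, which gives (2).
\end{proof}

\subsection{One abelian group}
It was discovered by Baumslag \cite{Baumslag} and Remeslennikov \cite{Rem} that
inverting suitable polynomials produces finitely presented metabelian groups. The
following lemma is a case of this, and we include a proof for completeness.

\begin{lemma}\label{lemma:metabelian}
If $X$ is a finite elementary abelian $2$-group, then $(X\otimes A)\rtimes U$ is
finitely presented.
\end{lemma}

\begin{proof}
Put $n_0=k\delta$. Let $\Gamma$ be the quotient of the free product
$(X\otimes R_{n_0})*U$ by the finitely many relations
\[
(y\otimes a)^{f_i}=y\otimes f_ia\qquad
(y\in X,\ a\in R_{n_0-\delta},\ 1\leq i\leq k).
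\]
For $n=n_0,n_0+\delta,n_0+2\delta,\dots$ we construct homomorphisms
$\phi_n\colon X\otimes R_n\to\Gamma$, each extending the one before, such that
\begin{equation}\label{eq:equiv}
\phi_n(y\otimes f_ia)=\phi_n(y\otimes a)^{f_i}\qquad(a\in R_{n-\delta}).
\end{equation}
The first of these is the natural map.

Given $\phi_n$, define a homomorphism $\psi_i$ on $X\otimes f_iR_n$ by
$\psi_i(y\otimes f_ia)=\phi_n(y\otimes a)^{f_i}$. For $i\neq j$ we have
$f_iR_n\cap f_jR_n=f_if_jR_{n-\delta}$, and by \eqref{eq:equiv} both $\psi_i$ and
$\psi_j$ send $y\otimes f_if_ja$ to $\phi_n(y\otimes a)^{f_if_j}$. So the $\psi_i$
determine one homomorphism $X\otimes e\to\Gamma$ for each $e\in\cB_{n+\delta}$.
Since $k\geq3$, any two members of $\cB_{n+\delta}$ lie in a common $f_iR_n$.
Hence the images of these homomorphisms commute, and together they define a
homomorphism $\phi_{n+\delta}$. It extends every $\psi_i$, by
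Lemma~\ref{lemma:basis}(1). By \eqref{eq:equiv} it agrees with $\phi_n$ on the
spaces $X\otimes f_iR_{n-\delta}$, and these span $X\otimes R_n$. So
$\phi_{n+\delta}$ extends $\phi_n$, and therefore satisfies \eqref{eq:equiv}.

The union of the $\phi_n$ is a homomorphism $\phi\colon X\otimes R\to\Gamma$. By
\eqref{eq:equiv}, the formula
$\phi(y\otimes f^{-j}a)=\phi(y\otimes a)^{f^{-j}}$ extends it to a
$U$-equivariant homomorphism on $X\otimes A$. This yields an inverse to the
natural map $\Gamma\to(X\otimes A)\rtimes U$.
\end{proof}

\section{Telescopes of finite $2$-groups and their presentations}
\label{section:telescope}

\subsection{The definition of the telescope}
Let $X_1,\dots,X_s$ be elementary abelian $2$-subgroups of a finite group $W$.
For subspaces $A_1,\dots,A_s$ of $A$ we form the free product
\[
\Pi(A_1,\dots,A_s)=(X_1\otimes A_1)*\cdots*(X_s\otimes A_s).
\]
It is a subgroup of $\Pi=\Pi(A,\dots,A)$. The group $U^s$ acts on $\Pi$, with its
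$i$th coordinate acting on the $i$th free factor by multiplication.

Each $s$-tuple $\xi=(\xi_1,\dots,\xi_s)$ of linear functionals $A\to\F$ defines an
\emph{evaluation} homomorphism
\[
\ev_\xi\colon\Pi\longrightarrow W,\qquad
y\otimes a\longmapsto y^{\xi_i(a)}\quad(y\in X_i,\ a\in A).
\]
Here the exponent is $0$ or $1$. Let $K$ be the intersection of the kernels of
all the evaluations. Since $U^s$ permutes the evaluations, it preserves $K$.

\begin{definition}
The \emph{telescope} of $(X_1,\dots,X_s)$ is the factor group $\Pi/K$.
\end{definition}

The telescope embeds in a Cartesian power of $\langle X_1,\dots,X_s\rangle$, and
so it satisfies every law of that group. For $s=1$ it is the localized module
$X_1\otimes A$.

\emph{In the rest of this section we assume that $\langle X_1,\dots,X_s\rangle$
is a $2$-group, of nilpotency class at most $\nu$.}

\subsection{A key lemma}
Let $\cB$ be a finite set of pairs $(i,e)$, with $1\leq i\leq s$ and $e\in A$, such
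that for each $i$ the elements $e$ paired with $i$ are linearly independent. Let
$\Pi_\cB$ be the subgroup of $\Pi$ generated by the groups $X_i\otimes e$ with
$(i,e)\in\cB$, and put $K_\cB=K\cap\Pi_\cB$. The proof of the next lemma is a
familiar argument of G.~Higman from the theory of varieties; see
\cite[Chapter~3]{Neumann}.

\begin{lemma}\label{lemma:key}
The group $K_\cB$ is the normal closure in $\Pi_\cB$ of the subgroups $K_\cC$
with $\cC\subseteq\cB$ and $|\cC|\leq\nu+1$.
\end{lemma}

\begin{proof}
Call this normal closure $J$. We use induction on $|\cB|$, and we may assume that
$|\cB|>\nu+1$. A left-normed commutator of weight $\nu+1$ in the generators
$y\otimes e$ lies in one of the $K_\cC$. Hence $\gamma_{\nu+1}(\Pi_\cB)\leq J$.

For $\beta=(i,e)\in\cB$, let $p_\beta$ be the retraction of $\Pi_\cB$ onto
$\Pi_{\cB\setminus\{\beta\}}$ which kills $X_i\otimes e$. These retractions commute
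with one another. By linear independence, $\ev_\xi\circ p_\beta$ is again the
restriction of an evaluation. So $p_\beta(K_\cB)\leq K_{\cB\setminus\{\beta\}}$, and
the latter group lies in $J$ by induction.

Let $w\in K_\cB$. Replace $w$ by $w\,p_\beta(w)^{-1}$, for each $\beta\in\cB$ in
turn. This does not change $w$ modulo $J$, and at the end $p_\beta(w)=1$ for
every $\beta$.

Suppose now that $w\in\gamma_j(\Pi_\cB)$, where $j\leq\nu$. The abelian group
$\gamma_j(\Pi_\cB)/\gamma_{j+1}(\Pi_\cB)$ is generated by commutators of weight $j$
in the generators. Since $j<|\cB|$, each of these is fixed by some $p_\beta$.
Therefore the endomorphism $\prod_\beta(1-p_\beta)$ of this abelian group is zero.
But it fixes the image of $w$, so $w\in\gamma_{j+1}(\Pi_\cB)$. Starting from $j=1$,
we conclude that $w\in\gamma_{\nu+1}(\Pi_\cB)\leq J$.
\end{proof}

\subsection{The presentation theorem}

\begin{theorem}\label{thm:telescope}
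Suppose that $k\geq\nu+2$. Then the following hold:
\begin{enumerate}
\item $K$ is the normal closure in $\Pi\rtimes U^s$ of a finite set;
\item $(\Pi/K)\rtimes U^s$ is finitely presented;
\item $(\Pi/K)\rtimes U^s$ is residually a finite $2$-group.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Put $K_n=K\cap\Pi(R_n,\dots,R_n)$. The evaluations have only finitely many
restrictions to the finitely generated group $\Pi(R_n,\dots,R_n)$. So $K_n$ has
finite index in this group and is finitely generated. Let $J$ be the normal
closure of $K_{k\delta}$ in $\Pi\rtimes U^s$. We show that $J=K$.

Suppose that $n\geq k\delta$ and $K_n\leq J$. Apply Lemma~\ref{lemma:key} to
$\cB=\{1,\dots,s\}\times\cB_{n+\delta}$, for which $K_\cB=K_{n+\delta}$. Let
$\cC\subseteq\cB$ have at most $\nu+1\leq k-1$ members. By
Lemma~\ref{lemma:basis}(2) there are indices $j_1,\dots,j_s$ with
\[
\Pi_\cC\leq\Pi(f_{j_1}R_n,\dots,f_{j_s}R_n).
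\]
Thus $K_\cC$ lies in the conjugate of $K_n$ by $(f_{j_1},\dots,f_{j_s})\in U^s$, and
so it lies in $J$. It follows that $K_{n+\delta}\leq J$.

Hence $J$ contains every $K_n$. Every element of $K$ is conjugate under $U^s$ to
an element of some $K_n$, so $J=K$.

(2) The group $\Pi\rtimes U^s$ is the free product of the groups
\[
(X_i\otimes A)\rtimes U^s\cong\big((X_i\otimes A)\rtimes U\big)\times U^{s-1}
\]
amalgamated along $U^s$. It is finitely presented by
Lemma~\ref{lemma:metabelian}, and (2) now follows from (1).

(3) Here we use the fact that the denominators lie in $1+I$. It gives
$A\leq\F[[x]]$, so that $\bigcap_jx^jA=0$, and it gives $A/x^jA\cong R/I^j$.
Moreover $U$ acts on $R/I^j$ through the finite $2$-group $1+I/I^j$.

Let $K(j)$ be the intersection of the kernels of the finitely many evaluations
whose functionals all vanish on $x^jA$. Then $K(j)$ is invariant under $U^s$, the
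group $\Pi/K(j)$ is a finite $2$-group, and $U^s$ acts on it through a finite
$2$-group.

Let $w\in\Pi\setminus K$. Then $w\in\Pi(A_0,\dots,A_0)$ for some finite subspace
$A_0$ of $A$. Choose $j$ with $A_0\cap x^jA=0$. Every functional on $A_0$ extends
to a functional on $A$ which vanishes on $x^jA$, so $w\notin K(j)$. Thus $wK$
survives in a quotient of $(\Pi/K)\rtimes U^s$ which is a finite $2$-group. The
elements outside $\Pi/K$ survive in such quotients of the free abelian group
$U^s$.
\end{proof}

\section{A triangle of finite $2$-groups}\label{section:triangle}

\subsection{A system of linear equations}
Let $L=\mathrm{GL}_4(2)$. This is a non-abelian group generated by its
involutions. A \emph{four-group} will mean a non-cyclic subgroup $E$ of $L$ of
order four, and $E^\#$ will denote the set of its three involutions.

The product of the elements of $E^\#$ is $1$. These relations form a system of
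linear equations with a non-trivial solution in the group $L$. We show that the
system has no non-zero solution in $\F$. Systems of this kind are familiar from
quantum information theory \cite{CLS}, and the calculation below is the magic
square of Mermin and Peres \cite{Mermin,Peres}.

\begin{lemma}\label{lemma:square}
Let $\phi$ be a function from the involutions of $L$ to $\F$ such that
$\sum_{z\in E^\#}\phi(z)=0$ for every four-group $E$. Then $\phi=0$.
\end{lemma}

\begin{proof}
Put $\phi(1)=0$. Then $\phi(gh)=\phi(g)+\phi(h)$ whenever $g$ and $h$ commute and
$g^2=h^2=1$. Write $t_{ij}$ for the elementary transvections, and put
\[
p_1=t_{12},\quad q_1=t_{24},\quad p_2=t_{13},\quad q_2=t_{34},\quad z=t_{14}.
\]
The element $z$ commutes with the other four, $[p_1,q_1]=[p_2,q_2]=z$, and each of
$p_1,q_1$ commutes with each of $p_2,q_2$. So $p_1p_2$ and $q_1q_2$ are commuting
involutions, and so are $p_1q_2$ and $q_1p_2$. Put $g=(p_1p_2)(q_1q_2)$. Then
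$(p_1q_2)(q_1p_2)=gz$, and hence
\[
\phi(g)=\phi(p_1)+\phi(p_2)+\phi(q_1)+\phi(q_2)=\phi(gz)=\phi(g)+\phi(z).
\]
Thus $\phi(z)=0$. The hypothesis is invariant under conjugation, so $\phi$
vanishes on all transvections. By the Jordan normal form, every other involution
is conjugate to $t_{12}t_{34}$, which is a product of two commuting transvections.
\end{proof}

The last sentence of this proof also shows that every involution lies in a
four-group.

\subsection{The three abelian groups}
Let $V$ be the vector space over $\F$ with a basis of symbols $v_{z,E}$, one for
each four-group $E$ and each $z\in E^\#$.

\begin{lemma}\label{lemma:span}
The space $V$ is spanned by the vectors
\[
r_E=\sum_{z\in E^\#}v_{z,E}\qquad\text{and}\qquad
s_{z,E,E'}=v_{z,E}+v_{z,E'},
\]
where $E$ and $E'$ are four-groups and, in the second expression, $z$ is an
involution in $E\cap E'$.
\end{lemma}

\begin{proof}
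Suppose that a linear functional $\lambda$ vanishes on all these vectors. Then
$\phi(z)=\lambda(v_{z,E})$ does not depend on $E$, and $\phi$ satisfies the
hypothesis of Lemma~\ref{lemma:square}. So $\lambda=0$.
\end{proof}

Choose a finite elementary abelian $2$-group $B$ containing distinct elements
$b_z$, one for each involution $z$ of $L$. Choose another such group $C$
containing distinct elements $c_E$, one for each four-group $E$.

\begin{definition}\label{def:admissible}
Suppose that we are given homomorphisms from $V$, $B$ and $C$ to a group, and
denote elements and their images by the same letters. This triple of
homomorphisms is \emph{admissible} if the following relations hold:
\begin{enumerate}
\item[(A1)] $B$ commutes with $C$;
\item[(A2)] the group $\langle V^b\mid b\in B\rangle$ is abelian, and $B$ commutes
with each of the elements
\[
\rho_E=\prod_{z\in E^\#}v_{z,E}^{\,b_z};
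\]
\item[(A3)] the group $\langle V^c\mid c\in C\rangle$ is abelian, and $C$ commutes
with each of the elements
\[
\sigma_{z,E,E'}=v_{z,E}^{\,c_E}\;v_{z,E'}^{\,c_{E'}}.
\]
\end{enumerate}
The \emph{base} of an admissible triple is the group
$M=\langle V^{bc}\mid b\in B,\ c\in C\rangle$.
\end{definition}

Each of the three conditions mentions only two of the three groups.

\subsection{A wreath product}
Let $W=L\wr(B\times C)$ be the standard wreath product. For $y\in L$ and
$g\in B\times C$, let $y[g]$ be the element of $L^{B\times C}$ with entry $y$ at $g$
and trivial entries elsewhere. Thus $y[g]^h=y[gh]$ for $h\in B\times C$. The
coordinates $b_zc_E$ are all different, so we can embed $V$ in $W$ by setting
\[
v_{z,E}=z[b_zc_E].
\]
From now on $V$, $B$ and $C$ are subgroups of this finite group $W$.

\begin{lemma}\label{lemma:model}
The inclusions of $V$, $B$ and $C$ in $W$ have the following properties.
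\begin{enumerate}
\item They form an admissible triple whose base is not abelian.
\item If one or more of them is replaced by the trivial homomorphism, the result
is an admissible triple whose base is abelian.
\item Any two of $V$, $B$, $C$ generate a metabelian $2$-group.
\end{enumerate}
\end{lemma}

\begin{proof}
The conjugates of the $v_{z,E}$ by elements of $B$ are the elements $z[bc_E]$ with
$z\in E^\#$. Those at any one coordinate have their entries in a single
four-group, so they all commute. The conjugates by elements of $C$ are the
elements $z[b_zc]$, and there is at most one of these at any coordinate. So they
also commute. Furthermore
\[
\rho_E=\prod_{z\in E^\#}z[c_E]=1,\qquad \sigma_{z,E,E'}=z[b_z]\,z[b_z]=1.
\]
The triple is therefore admissible. Its base contains $z[g]$ for every involution
$z$ and every $g$, so it is $L^{B\times C}$. This proves (1), and (3) follows from
(A1)--(A3).

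Each of the conditions (A1)--(A3) holds automatically when one of the two groups
mentioned in it maps trivially. So the triples in (2) are admissible. The base of
such a triple lies in $\langle V^b\mid b\in B\rangle$ or in
$\langle V^c\mid c\in C\rangle$, and hence is abelian.
\end{proof}

\subsection{The derived group of the base}
We come now to the property for which the relations (A1)--(A3) were designed.

\begin{proposition}\label{prop:perfect}
Let $M$ be the base of any admissible triple. Then
\begin{enumerate}
\item $[[v,b],c]\in M'$ for all $v\in V$, $b\in B$ and $c\in C$;
\item $M'$ is perfect.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $H$ be the group generated by the images of $V$, $B$ and $C$. By (A1), $M$ is
normal in $H$ and $H/M$ is a quotient of $B\times C$. Since $M$ is generated by
finitely many elements of order at most two, $\overline M=M/M'$ is a finite vector
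space over $\F$. It is a module over the commutative ring $\F[B\times C]$,
generated by the image of $V$. The augmentation ideal $\mathfrak m$ of this ring
is nilpotent.

(1) Let $I_B$ and $I_C$ be the ideals generated by the elements $b-1$ and $c-1$
respectively, and put $Z=\overline MI_BI_C$. Let $\omega\in I_BI_C$. By (A2), the
image $\sum_z v_{z,E}\,b_z$ of $\rho_E$ in $\overline M$ is annihilated by $I_B$.
Hence
\[
r_E\,\omega=\sum_{z\in E^\#}v_{z,E}\,\omega\,(1-b_z)\in Z\mathfrak m .
\]
In the same way, (A3) gives $s_{z,E,E'}\,\omega\in Z\mathfrak m$. By
Lemma~\ref{lemma:span} we have $Z=Z\mathfrak m$, and so $Z=0$. Thus
\begin{equation}\label{eq:mixed}
\overline M(b-1)(c-1)=0\qquad(b\in B,\ c\in C),
\end{equation}
which proves (1).

(2) The group $M'$ has finite index in $M$, so it is finitely generated. Suppose
that it is not perfect. Then $D=M'/M''(M')^\ell$ is a non-trivial finite group for
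some prime $\ell$. We derive a contradiction in each of two cases.

\smallskip
\emph{Case 1: $\ell=2$.} The group $H/M''(M')^2$ is a finite $2$-group, and $D$ is
a non-trivial normal subgroup of it. So $H$ has a quotient in which the image of
$M'$ is central of order two. Commutation in this quotient defines a non-zero
bilinear form
\[
\beta\colon\overline M\times\overline M\longrightarrow\F
\]
which is invariant under $B\times C$. Let $v,v'\in V$, $b\in B$ and $c\in C$. By
\eqref{eq:mixed},
\[
\beta(v,v'bc)=\beta(v,v'b)+\beta(v,v'c)+\beta(v,v').
\]
The three terms on the right vanish by (A2) and (A3). Since $\beta$ is invariant
and $V$ generates the module $\overline M$, it follows that $\beta=0$. This is a
contradiction.

\smallskip
\emph{Case 2: $\ell$ is odd.} By the Schur--Zassenhaus theorem,
$M/M''(M')^\ell\cong D\rtimes\overline M$. Since $\overline M$ is an elementary
abelian $2$-group, $D$ is a direct sum of one-dimensional $\overline M$-modules.
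Since $D$ is the derived group of $D\rtimes\overline M$, the action on each summand
is non-trivial. Consequently there is a homomorphism $\pi$ of $M$ onto the dihedral
group of order $2\ell$. We will use the fact that distinct involutions of this
dihedral group do not commute.

Place the subgroup $\pi(V^{bc})$ at the position $(b,c)$ of a grid. Conjugating
(A2) and (A3), we see that two of these subgroups commute if their positions have
a coordinate in common. Each has order at most two, and together they generate
the dihedral group. So there are positions $(b_1,c_1)$ and $(b_2,c_2)$ which carry
distinct subgroups $T_1$ and $T_2$ of order two. For all $b$ and $c$ we then have
\[
\pi(V^{bc_i})\leq T_i,\qquad \pi(V^{b_ic})\leq T_i\qquad(i=1,2).
\]
In particular, the subgroups at $(b_1,c_2)$ and $(b_2,c_1)$ are trivial. Moreover,
for each $b$ at least one of the subgroups at $(b,c_1)$ and $(b,c_2)$ is trivial,
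because these two subgroups commute.

Let $\chi\colon M\to\F$ be the composite of $\pi$ with the homomorphism of the
dihedral group onto $\F$. Define linear functionals $\psi(b,c)$ on $V$ by
\[
\psi(b,c)(v)=\chi(v^{bc}).
\]
Then $\psi(b,c)=0$ exactly when $\pi(V^{bc})$ is trivial. In particular
$\lambda=\psi(b_1,c_1)$ is not zero. By \eqref{eq:mixed}, the sum
$\psi(b,c_1)+\psi(b,c_2)$ does not depend on $b$. Its value at $b=b_1$ is $\lambda$,
and one of its two terms is always zero. Therefore
\[
\psi(b,c_1)=h(b)\lambda
\]
for some function $h\colon B\to\F$. This function is not constant, since $h(b_1)=1$
and $h(b_2)=0$.

Let $E$ be a four-group. By (A2), the element $\rho_E^{\,bc_1}$ does not depend on
$b$. Applying $\chi$, we find that
\[
b\longmapsto\sum_{z\in E^\#}\lambda(v_{z,E})\,h(b_zb)
\]
is a constant function. This function is $\eta\cdot h$, where
$\eta=\sum_z\lambda(v_{z,E})\,b_z\in\F[B]$ acts on functions by translation. Since
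$B$ is an elementary abelian $2$-group, $\eta^2=\lambda(r_E)\cdot1$. If
$\lambda(r_E)=1$, then $h=\eta\cdot(\eta\cdot h)$ would be constant. So
$\lambda(r_E)=0$.

Now exchange the roles of $B$ and $C$. We obtain $\psi(b_1,c)=h'(c)\lambda$, with
the same functional $\lambda$ and a non-constant function $h'\colon C\to\F$. The
same argument, with (A3) in place of (A2), shows that $\lambda$ vanishes on every
$s_{z,E,E'}$. By Lemma~\ref{lemma:span}, $\lambda=0$. This contradiction completes
the proof.
\end{proof}

\section{The construction and the proof of the main theorem}\label{section:proof}

\subsection{Gluing three telescopes}
We keep the wreath product $W$ of \S\ref{section:triangle}, and we put
\[
X_1=V,\qquad X_2=B,\qquad X_3=C,\qquad W_{ij}=\langle X_i,X_j\rangle\leq W.
\]
By Lemma~\ref{lemma:model}(3), the $W_{ij}$ are finite $2$-groups. Let $\nu\geq1$
bound their nilpotency classes, and construct $A$ and $U$ as in
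\S\ref{section:local} with $k=\nu+2$. Put
\[
\bX_i=X_i\otimes A,\qquad \Pi=\bX_1*\bX_2*\bX_3 .
\]
For $i<j$, let $\Lambda_{ij}=(\bX_i*\bX_j)/K_{ij}$ be the telescope of the pair
$(X_i,X_j)$. We define $P_0$ to be the quotient of $\Pi$ by the normal closure of
$K_{12}\cup K_{13}\cup K_{23}$. The group $U^3$ acts on $P_0$, and every evaluation
$\Pi\to W$ factors through $P_0$.

Write $\deg$ for the degree of a rational function, with $\deg0=-\infty$. Define a
homomorphism of $U^3$ onto $\Z$ by
\[
d(u_1,u_2,u_3)=(\deg u_1+\deg u_2+\deg u_3)/\delta,
\]
and put
\[
Q=\ker d,\qquad P=P_0\rtimes Q.
\]
We will use two properties of $Q$:
\begin{enumerate}
\item[(Q1)] the projection of $Q$ to any two of the three coordinates is onto
$U^2$;
\item[(Q2)] if $(u_1,u_2,u_3)\in Q$, then $\deg u_i\leq0$ for at least one $i$.
\end{enumerate}
The first holds because the remaining coordinate can be taken to be a suitable
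power of $f_1$. The second is immediate.

\begin{lemma}\label{lemma:Pfp}
The group $P$ is finitely presented.
\end{lemma}

\begin{proof}
By (Q1), each coordinate projection $Q\to U$ is onto, and it splits because $U$ is
free abelian. So $\bX_i\rtimes Q$ is the direct product of $\bX_i\rtimes U$ and a
free abelian group of finite rank. It is finitely presented by
Lemma~\ref{lemma:metabelian}. Hence so is $\Pi\rtimes Q$, which is the free product
of these three groups amalgamated along $Q$.

By (Q1) again, $Q$ induces the same automorphisms of $\bX_i*\bX_j$ as $U^2$ does.
Theorem~\ref{thm:telescope}(1) now shows that the normal closure of $K_{ij}$ in
$\Pi\rtimes Q$ is the normal closure of a finite set.
\end{proof}

\subsection{A perfect normal subgroup}
Let $\ba=(a_1,a_2,a_3)\in A^3$, and consider the homomorphisms
\[
X_i\longrightarrow P_0,\qquad y\longmapsto y\otimes a_i\qquad(i=1,2,3).
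\]
They form an admissible triple. Indeed, each relator required by
Definition~\ref{def:admissible} lies in one of the groups $\bX_i*\bX_j$. By
Lemma~\ref{lemma:model}(1) and (2) it is killed by every evaluation, and so it
lies in $K_{ij}$.

Let $M(\ba)\leq P_0$ be the base of this triple, and let $N$ be the normal closure
in $P_0$ of all the groups $M(\ba)'$. Since $U^3$ permutes these groups, it
preserves $N$. In particular, $N$ is normal in $P$.

\begin{lemma}\label{lemma:Nperfect}
The group $N$ is perfect.
\end{lemma}

\begin{proof}
It is generated by conjugates of the groups $M(\ba)'$, and these are perfect by
Proposition~\ref{prop:perfect}(2).
\end{proof}

\begin{lemma}\label{lemma:Ninfinite}
The group $N$ is not the normal closure in $P$ of a finite set.
\end{lemma}

\begin{proof}
Suppose that it is. Then $N$ is the normal closure in $P$ of finitely many of the
groups $M(\ba)'$. Choose $r\geq0$ so that all the entries of these finitely many
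triples $\ba$ have degree at most $r$.

Expand the elements of $A$ as Laurent series in $x^{-1}$, and let $\zeta(a)$ be the
coefficient of $x^{r+1}$ in $a$. Then $\zeta$ is a linear functional on $A$ which
vanishes on the elements of degree at most $r$. For $q=(u_1,u_2,u_3)\in Q$, let
$\theta_q\colon P_0\to W$ be the evaluation given by the three functionals
$a\mapsto\zeta(u_ia)$. The action of $Q$ permutes the $\theta_q$, so
\[
T=\bigcap_{q\in Q}\ker\theta_q
\]
is a normal subgroup of $P$.

Let $\ba$ be one of our finitely many triples, and let $q\in Q$. By (Q2) there is an
$i$ with $\deg(u_ia_i)\leq r$. For this $i$, the homomorphism $\theta_q$ kills
$X_i\otimes a_i$. So $\theta_q(M(\ba))$ is abelian, by Lemma~\ref{lemma:model}(2).
Thus $M(\ba)'\leq T$, and it follows that $N\leq T$.

On the other hand, take $q=(1,1,1)$ and $\ba=(x^{r+1},x^{r+1},x^{r+1})$. Then
$\theta_q(M(\ba))$ is not abelian, by Lemma~\ref{lemma:model}(1). So
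$N\not\leq T$, a contradiction.
\end{proof}

\subsection{The solvable quotient}
We now identify the group $\Lambda=P_0/N$. Embed $X_1$ diagonally in
$W_{12}\times W_{13}$, embed $X_2$ in the first factor, and embed $X_3$ in the second.

\begin{lemma}\label{lemma:quotient}
As a quotient of $\Pi$, the group $\Lambda$ is the telescope of these three
subgroups of the finite $2$-group $W_{12}\times W_{13}$. In particular, $\Lambda$ is
metabelian and is nilpotent of class at most $\nu$.
\end{lemma}

\begin{proof}
Consider the homomorphism $\Pi\to\Lambda_{12}$ which kills $\bX_3$. Its composite with
any evaluation of $\Lambda_{12}$ is an evaluation $\Pi\to W$ with $\xi_3=0$. So it
factors through a homomorphism $\pi_2\colon P_0\to\Lambda_{12}$. The natural map
$\Lambda_{12}\to P_0$ is a section of $\pi_2$, and we identify $\Lambda_{12}$ with the
subgroup $\langle\bX_1,\bX_2\rangle$ of $P_0$. In the same way we obtain a retraction
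$\pi_3\colon P_0\to\Lambda_{13}$ which kills $\bX_2$.

An evaluation of $\Pi$ in $W_{12}\times W_{13}$ is a pair consisting of an evaluation
of $\Lambda_{12}$ and an evaluation of $\Lambda_{13}$, with the same first functional.
So the telescope in the statement is $P_0/(\ker\pi_2\cap\ker\pi_3)$, and we must
prove that
\[
N=\ker\pi_2\cap\ker\pi_3 .
\]
Since $N$ is perfect and the $\Lambda_{ij}$ are nilpotent, $N$ lies in both kernels.

For $j=2,3$, let $Y_j$ be the normal closure of $\bX_j$ in $\Lambda_{1j}$. It is
generated by the conjugates of $\bX_j$ by elements of $\bX_1$. The evaluations with
$\xi_j=0$ show that $\bX_1\cap Y_j=1$.

The normal closure of $\bX_1$ in $\Lambda_{12}$ is abelian, since this is true after
every evaluation. Hence $[gg',y]=[g,y][g',y]$ for $g,g'\in\bX_1$ and $y\in\bX_2$. It
follows that $Y_2$ is generated by the elements
\[
b\otimes a_2\qquad\text{and}\qquad[v\otimes a_1,\,b\otimes a_2]
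\qquad(v\in V,\ b\in B,\ a_1,a_2\in A).
\]
By (A1) and Proposition~\ref{prop:perfect}(1), these elements commute with $\bX_3$
modulo $N$. Since $\bX_1$ normalizes $Y_2$, the groups $Y_2$ and $Y_3$ commute modulo
$N$. Their images are therefore normal in $P_0/N$, and
\[
P_0=\bX_1Y_2Y_3N .
\]

Suppose finally that $w=gy_2y_3$, with $g\in\bX_1$ and $y_j\in Y_j$, lies in both
kernels. Then $gy_2=\pi_2(w)=1$, so $g=y_2=1$. Hence $y_3=\pi_3(w)=1$ as well. This
proves the reverse inclusion.
\end{proof}

Our main theorem now follows.

\begin{theorem}\label{thm:main}
There is a finitely presented group $\widehat G=\Lambda\rtimes\Z^m$, with
$\Lambda$ nilpotent and metabelian, and there is a homomorphism $d$ of
$\widehat G$ onto $\Z$, whose kernel $G$ has the following properties:
\begin{enumerate}
\item $G$ is of type $\FP_2$;
\item $G$ is not finitely presented;
\item $G$ is solvable of derived length three, nilpotent-by-abelian, and
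residually a finite $2$-group.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $\widehat G=\Lambda\rtimes U^3$, so that $m=3k$. By Lemma~\ref{lemma:quotient} and
Theorem~\ref{thm:telescope}, the group $\widehat G$ is finitely presented and is
residually a finite $2$-group. Extend $d$ to $\widehat G$ by letting it vanish on
$\Lambda$. Its kernel is
\[
G=\Lambda\rtimes Q=P/N,
\]
and $P$ is finitely presented by Lemma~\ref{lemma:Pfp}.

Statement (1) follows from Lemmas~\ref{lemma:Nperfect} and
\ref{lemma:standard}(1). Statement (2) follows from Lemmas~\ref{lemma:Ninfinite}
and \ref{lemma:standard}(2).

As to (3), $G$ is residually a finite $2$-group because $\widehat G$ is. Since
$\Lambda$ is nilpotent and metabelian and $Q$ is abelian, $G$ is
nilpotent-by-abelian and has derived length at most three. It is not metabelian,
by (1), (2) and the Bieri--Strebel Theorem.
\end{proof}

\section{Some consequences of the main theorem}\label{section:conseq}

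\begin{theorem}\label{thm:derived}
There is a finitely presented group whose third derived group is perfect and is
not the normal closure of any finite set.
\end{theorem}

\begin{proof}
Take the group $P$ of \S\ref{section:proof}. Since $P/N$ has derived length three,
$P'''\leq N$. Since $N$ is perfect, $N\leq P'''$. Now apply
Lemma~\ref{lemma:Ninfinite}.
\end{proof}

Thus $G$ is the largest solvable quotient of $P$. Being residually nilpotent, it
is the largest residually nilpotent quotient of $P$ as well.

For the last theorem we need the following result. Its homological half is due
to Bieri and Renz \cite{BR}, and its homotopical half to Renz \cite{Renz}.

\begin{brthm}
Let $\chi$ be a homomorphism of a finitely presented group $\Gamma$ onto $\Z$.
\begin{enumerate}
\item The kernel of $\chi$ is of type $\FP_2$ if and only if $[\chi]$ and $[-\chi]$
both lie in $\Sigma^2(\Gamma;\Z)$.
\item The kernel of $\chi$ is finitely presented if and only if $[\chi]$ and
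$[-\chi]$ both lie in $\Sigma^2(\Gamma)$.
\end{enumerate}
\end{brthm}

\begin{theorem}\label{thm:sigma}
There is a finitely presented solvable group $\widehat G$ with
$\Sigma^2(\widehat G)\neq\Sigma^2(\widehat G;\Z)$.
\end{theorem}

\begin{proof}
Take $\widehat G$ and $d$ as in Theorem~\ref{thm:main}. By the criterion, both
$[d]$ and $[-d]$ lie in $\Sigma^2(\widehat G;\Z)$, while at least one of them lies
outside $\Sigma^2(\widehat G)$.
\end{proof}

\begin{remark}
Our construction depends on elements of order two, and it concerns type $\FP_2$
only. We do not know whether there is a torsion-free solvable example. Nor do we
know whether, for every $n$, there is a solvable group of type $\FP_n$ which is not
finitely presented. By Kropholler's theorem, no single solvable group can serve
for all $n$.
\end{remark}

\end{document}
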